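\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{introA}{Theorem~\ref{thm:main}}
\newtheorem*{introB}{Theorem~\ref{thm:reeb}}
\newtheorem*{introC}{Theorem~\ref{thm:sphere}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\curl}{curl}

\title{Flows containing every link in a 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{universal template, closed orbit, arc diagram, Reeb flow, Beltrami field}
\subjclass[2020]{57K10, 37C27, 57K33, 35Q31}

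\begin{document}

\begin{abstract}
We show that every closed oriented 3-manifold contains a universal template: a branched surface with a semiflow whose closed orbits represent all links in the manifold. For the 3-sphere this is a theorem of Ghrist. Our proof draws every link without crossings on a fixed directed 2-complex and converts these diagrams into closed orbits. We deduce that every contact structure has a Reeb flow containing every link. Finally, we construct steady Euler flows containing every link on the round 3-sphere.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The closed orbits of a three-dimensional flow are knots, and since the work of Birman and Williams \cite{BW} they have been studied by projecting them to branched surfaces called templates. Birman and Williams conjectured that no template carries all knots. Ghrist \cite{Ghrist} disproved this by finding a \emph{universal} template in $S^3$, which carries every link. Universal templates have since been found in explicit differential equations \cite{GH}, in bifurcations of Morse--Smale flows \cite{GY}, and in flows transverse to fibrations of link complements \cite{GK}. The book \cite{GHS} surveys the subject.

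These results concern links in $S^3$. A copy of Ghrist's template can be placed in a ball in any 3-manifold $M$, but it then carries only the links that lie in a ball. This paper settles the corresponding problem for all links in $M$, which as far as we know was open for every closed manifold other than $S^3$.

\begin{introA}
Every closed, connected, oriented 3-manifold $M$ contains a template whose closed orbits represent every link in $M$.
\end{introA}

The starting point is an idea of Brand, Burton, Dancso, He, Jackson and Licata \cite{Spines}. Extending Dynnikov's three-page diagrams \cite{Dynnikov}, they draw all links in $M$ without crossings on one fixed 2-complex, using its triple lines to let strands pass one another. We show that this can be done with every strand running in a prescribed direction. We then place two hyperbolic closed orbits beside each branch line. The position of a strand along the line is recorded by how many times an orbit winds around them, and the twisting caused by the first is undone by the second. The use of two oppositely handed loops goes back to \cite{Ghrist}, but our proof does not rely on Ghrist's theorem.

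The construction is flexible enough to be carried out with geometric flows. We say that a flow \emph{contains} a link if some finite union of its closed orbits is isotopic to that link. Etnyre and Ghrist \cite{EG} found a Reeb flow containing every link for the tight contact structure on $S^3$. We obtain one for every contact structure.

\begin{introB}
Every closed, connected contact 3-manifold $(M,\xi)$ has a contact form whose Reeb flow contains every link in $M$.
\end{introB}

A Reeb flow is a steady Euler flow for some Riemannian metric \cite{EG}, but this gives no control of the metric. For the Euclidean metric, Enciso and Peralta-Salas \cite{EP} realise any locally finite link, so all link types occur if they are allowed to escape to infinity. On the round sphere, Enciso, Peralta-Salas and Torres de Lizaur \cite{EPT} realise any one finite link, by a flow that depends on the link. Horseshoes in steady Euler flows are constructed in \cite{EPR,BFP}, without prescribing how they are knotted. We show that a single flow on the round sphere suffices for all links.

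\begin{introC}
There is a real-analytic steady Euler flow on the round 3-sphere that contains every link.
\end{introC}

The same conclusion holds, with a smooth flow, for an arbitrary metric on an arbitrary $M$ once a point is removed (Theorem~\ref{thm:punctured}).

\section{Definitions}

In what follows $M$ is a closed, connected, oriented 3-manifold. Links are tame and oriented, with finitely many components, and vector fields are smooth. We first describe the invariant sets that we will construct.

\begin{definition}
Let $X$ be a vector field on an open subset of $M$. A \emph{network} for $X$ is a compact set $K$ consisting of
\begin{enumerate}
\item finitely many hyperbolic closed orbits of saddle type; and
\item finitely many \emph{connecting orbits}, each a transverse intersection of an unstable and a stable manifold of these closed orbits.
\end{enumerate}
The network is \emph{universal} if, for every neighbourhood $U$ of $K$, every link in $M$ is isotopic to a union of closed orbits lying in $U$. It is \emph{conservative} if $X$ preserves a volume form near $K$.
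\end{definition}

These properties are unchanged by isotopies of $M$ and by multiplying $X$ by a positive function. In the conservative case we record the flow by the closed 2-form $\Omega=\iota_X\vol$, where $\vol$ is a positive invariant volume form.

We use three standard facts from hyperbolic dynamics.
\begin{enumerate}
\item[(H1)] A network has arbitrarily small compact neighbourhoods whose maximal invariant set $\Lambda$ is isolated, hyperbolic, and the suspension of a subshift of finite type \cite{Shilnikov,Alekseev}.
\item[(H2)] Collapsing a neighbourhood of such a set $\Lambda$ along the stable direction gives a \emph{template}, that is, an embedded compact branched surface with an expanding semiflow. Every finite union of closed orbits in $\Lambda$ is isotopic to a union of closed orbits of the template \cite{BW}, \cite[Chapter~2]{GHS}.
\item[(H3)] For $Y$ sufficiently $C^1$-close to $X$ near $\Lambda$, there is an embedding $h_Y\colon\Lambda\to M$ onto a hyperbolic set of $Y$ that takes orbits to orbits. It depends continuously on $Y$, and $h_X$ is the inclusion \cite[Chapter~5]{FH}.
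\end{enumerate}

\begin{lemma}[Stability Lemma]\label{lem:stable}
If $K$ is a universal network for $X$, and $Y$ is sufficiently $C^1$-close to $X$ on a fixed neighbourhood of $K$, then $h_Y(K)$ is a universal network for $Y$.
\end{lemma}

\begin{proof}
The set $h_Y(K)$ is a network by (H3). Let $L\subset\Lambda$ be a finite union of closed orbits, and put $Y_s=(1-s)X+sY$. The components of $h_{Y_s}(L)$ are disjoint hyperbolic closed orbits, so they vary smoothly with $s$. Thus $h_Y(L)$ is isotopic to $L$. If $L$ lies close enough to $K$, then $h_Y(L)$ lies in any given neighbourhood of $h_Y(K)$.
\end{proof}

\begin{remark}\label{rmk:distance}
The orbits of $h_Y(K)$ are the locally unique continuations of those of $K$. In particular, $h_Y(K)=K$ if $Y=X$ along $K$. In general, the closed orbits, and any fixed compact segments of the connecting orbits, move by $O(\|Y-X\|_{C^2})$. This follows from the implicit function theorem and the differentiable dependence of local invariant manifolds on the field.
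\end{remark}

Next we define a directed version of the arc diagrams of \cite{Spines}. Let $F$ be a compact oriented surface with an embedding $F\times[0,1]\subset M$. We call the second coordinate \emph{height}.

\begin{definition}
A \emph{track} is a finite directed graph $\Gamma$ in the interior of $F$ such that each vertex has both incoming and outgoing edges, with the incoming edges consecutive in the cyclic order. The complex $\Gamma\times[0,1]$ has a \emph{branch line} $v\times[0,1]$ for each vertex $v$ and a \emph{face} $e\times[0,1]$ for each edge $e$. An \emph{arc diagram} on $\Gamma$ is a link contained in $\Gamma\times(0,1)$ that meets each face in disjoint arcs, all running from the initial branch line of the face to the terminal one.
\end{definition}

Let $S$ be the finite set of points where an arc diagram meets the branch lines. For $j\in S$, write $j^-$ and $j^+$ for the previous and next points of $S$ along the link. The absence of crossings says that
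\begin{equation}\label{eq:order}
\text{if $i$ and $j$ leave along the same face and $i$ is below $j$, then $i^+$ is below $j^+$.}
\end{equation}

\section{Arc diagrams on tracks}

The goal of this section is to find one track that serves for all links.

\begin{proposition}\label{prop:diagram}
There are an embedding $F\times[0,1]\subset M$ and a track $\Gamma\subset F$ such that every link in $M$ is isotopic to an arc diagram on $\Gamma$.
\end{proposition}

\subsection{The track}
Choose an open book decomposition of $M$ whose monodromy is the identity on a collar of the boundary of the page. Let $F$ be the page with a thin part of this collar removed, and embed $F\times[0,1]$ so that height is a rescaling of the page parameter. Let $F_0\subset F$ be obtained by removing a slightly wider part of the collar.

Inside the collar, near a short arc of the binding, choose a directed arc $q\subset F_0$ parallel to the binding. Join the head of $q$ to its tail by three short arcs $\ell$, $r$ and $o$, with interiors disjoint from each other and from $q$, so that
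\begin{enumerate}
\item $\ell$ and $r$ lie on opposite sides of $q$ and bound a disc $D$ in the interior of $F_0$, with $r$ on the side nearer the binding; and
\item $o$ runs outside $r$ and leaves $F_0$ along a single subarc.
\end{enumerate}
Choose further paths $w_1,\dots,w_m$ from the head of $q$ to its tail, running in the interior of $F_0-D$. We require the loops $w_i\ell^{-1}$ to represent a set of generators of $\pi_1(F_0-\operatorname{int}D)$ together with their inverses.

Put the $w_i$ in general position with themselves, each other and $o$. Let $\Gamma$ be the union of $q,\ell,r,o$ and the $w_i$, with a vertex at each end of $q$ and at each double point. The head of $q$ has one incoming edge, its tail has one outgoing edge, and the two incoming edges at a double point are adjacent. Hence $\Gamma$ is a track.

\subsection{Forward motions}
Place $n$ tokens at distinct interior points of $q$, and use this configuration as the base point of the surface braid group $B_n(F_0)$. A \emph{forward motion} is a loop of unordered configurations in which the tokens travel along $q,\ell,r$ and the $w_i$ without ever moving backwards. Tokens may pause, but not at vertices. Undirected motions of this kind are the subject of graph braid groups \cite{GhristGraphs}.

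\begin{lemma}[Overtaking Lemma]\label{lem:forward}
Every element of $B_n(F_0)$ is represented by a forward motion.
\end{lemma}

\begin{proof}
The braids represented by forward motions form a monoid $\mathcal M$. For $w\in\{\ell,r,w_1,\dots,w_m\}$, let $\delta(w)\in\mathcal M$ be the motion in which the front token travels along $w$ to the back of the queue, while the others advance by one place.

The circles $q\cup\ell$ and $q\cup r$ are oppositely oriented in $D$. Therefore $\delta(\ell)^n$ and $\delta(r)^n$ are opposite full twists of all the tokens, and $\delta(\ell)^n\delta(r)^n=1$. It follows that $\delta(\ell)$ and $\delta(r)$ are invertible in $\mathcal M$.

Suppose $n\geq2$. Send the first token along $\ell$ and the second along $r$. If they rejoin the queue in the order in which they left, the braid is $\delta(\ell)\delta(r)$. If they rejoin in the other order, it is $\delta(\ell)\delta(r)\sigma$, where $\sigma$ is a half twist, of one sign, of the last two tokens. Exchanging the roles of $\ell$ and $r$ gives $\delta(r)\delta(\ell)\sigma^{-1}$. Thus $\sigma^{\pm1}\in\mathcal M$. Conjugating by powers of $\delta(\ell)$ gives all the Artin generators and their inverses, so $\mathcal M$ contains every braid in $D$.

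The braid $\delta(w_i)\delta(\ell)^{-1}\in\mathcal M$ pushes the front token around $w_i\ell^{-1}$. By van Kampen's theorem, these loops and loops in $D$ generate, as a monoid, the fundamental group of the complement of the other tokens in $F_0$. So $\mathcal M$ contains all pushes of the front token. By conjugation it contains all pushes of any single token. These generate the pure braid group, by the Fadell--Neuwirth exact sequence. Since braids in $D$ realise all permutations, $\mathcal M=B_n(F_0)$.
\end{proof}

\begin{remark}
The overtaking step is a directed form of the Clearing move of \cite{Spines}. Two strands that need to cross are sent through different faces at a branch line.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:diagram}]
By Alexander's theorem for open books \cite{Skora,Pavelescu}, every link is isotopic to one that avoids the binding and is positively transverse to the pages. We may arrange that it consists of a braid $\beta$ in $F_0\times[\frac13,\frac23]$, with ends on $q$, closed by a band of parallel arcs that runs around the binding. By Lemma~\ref{lem:forward}, we may take $\beta$ to be the trace of a forward motion, with height as time. This trace lies in $\Gamma\times[\frac13,\frac23]$.

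We now close $\beta$ within $\Gamma\times(0,1)$. Number the places in the queue from the front, and choose heights $\frac23<h_1<\dots<h_n<1$. The strand ending in place $i$ rises to height $h_i$ and then runs horizontally forwards along $q$ and $o$. Over the part of $o$ outside $F_0$, all the strands descend in parallel by $\frac23$. Strand $i$ continues horizontally along $o$ and $q$ to place $i$, where it rises to height $\frac13$. The order of the $h_i$ makes these closing arcs disjoint, and their interiors avoid $F_0\times[\frac13,\frac23]$. The result is an arc diagram.

Take a cylinder around the chosen arc of the binding that contains both the old and the new closing bands. Removing its intersection with $F_0\times[\frac13,\frac23]$ leaves a ball. Both bands are unknotted and untwisted in this ball, since closing the trivial braid gives parallel meridians in one case and parallel horizontal copies of $q\cup o$ in the other. The bands are therefore isotopic, and the arc diagram represents the given link.
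\end{proof}

\section{From arc diagrams to closed orbits}

Fix a track as in Proposition~\ref{prop:diagram}. Split each vertex $v$ into two vertices joined by a new edge from $v'$ to $v''$, so that $v'$ receives the incoming edges and $v''$ emits the outgoing ones. Give these vertices the signs $\varepsilon(v')=1$ and $\varepsilon(v'')=-1$. An arc diagram extends over the new faces by horizontal arcs. From now on $\Gamma$ denotes the new track.

\subsection{The thickened track}
Fix a small $\eta\in(0,1)$ and rescale height to a coordinate $t\in[0,\eta]$. Thicken $\Gamma$ in $F$, using a coordinate $s$ along the track and a coordinate $u$ that increases to its left. The product of this thickening with $[0,\eta]$ consists of
\begin{enumerate}
\item a \emph{block} $[0,1]\times[-1,1]\times[0,\eta]$ for each vertex; and
\item a \emph{tube} $[0,1]\times[0,\eta]\times[0,\eta]$ for each edge.
\end{enumerate}
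Each has coordinates $(s,u,t)$. The tube of $e$ starts on the side $s=1$ of its initial block, where it is attached by a translation $u\mapsto a_e+u$. It ends on the side $s=0$ of its terminal block, where it is attached by a translation $u\mapsto b_e+u$. We take $\eta$ small enough for the attaching squares to be disjoint.

Call a family of strands in a block or tube \emph{layered} if each is a graph over the $s$-interval, and if their heights are distinct and in the same order for all $s$.

\begin{lemma}\label{lem:layered}
Let $L$ be an arc diagram. Suppose that a link $L'$ has one strand in the appropriate block for each point of $S$ and one strand in the appropriate tube for each arc of $L$, joined as in $L$. If the strands in every block and tube are layered in the order given by $L$, then $L'$ is isotopic to $L$.
\end{lemma}

\begin{proof}
After its arcs are straightened and made horizontal near the branch lines, $L$ itself has this form. Interpolate linearly between corresponding strands of $L$ and $L'$. The strict height order is preserved, so no two strands meet.
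\end{proof}

\subsection{The vector field}
In each tube, let the flow lines be the straight segments
\begin{equation}\label{eq:tube}
\text{from }(0,u,t)\text{ to }(1,\eta-t,u).
\end{equation}
The end-to-end map is a quarter turn $J$ of the square. The segments are disjoint because $(1-s)I+sJ$ is invertible.

Enlarge each block slightly to a solid cylinder $[0,1]\times D^2$, with the same coordinate $s$. Parametrise the disc so that $(1+t,u)$ extend to polar coordinates on it, with $t\in[-1,1]$ and $u\in\R/2\pi\Z$. The block is then the part of the cylinder where $|u|\leq1$ and $0\leq t\leq\eta$.

Consider the bent strip
\[
Q=\{(x,y)\in[0,1]^2 : xy\leq\eta\}.
\]
Embed $Q$ in the $(s,t)$-rectangle $[0,1]\times(-1,1)$ so that the end $y=1$ lies on $s=0$ with $t=x$, the end $x=1$ lies on $s=1$ with $t=y$, and the rest lies in the interior. Rotate $Q$ about the axis of the cylinder. On the resulting solid torus put
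\[
X=x\,\partial_x-y\,\partial_y+\varepsilon\,\partial_u,
\]
where $\varepsilon$ is the sign of the vertex. An orbit entering at height $c>0$ stays on the annulus $xy=c$ and leaves after time $\log(1/c)$. The passage through the cylinder is therefore
\begin{equation}\label{eq:cylinder}
(u,c)\longmapsto\bigl(u+\varepsilon\log(1/c),\,c\bigr).
\end{equation}

These formulas extend a little beyond the sides of the tubes and of $Q$. The flow lines cross the attaching squares transversally, so their corners there can be rounded without changing transition maps or link types. This gives a smooth vector field $X$.

\begin{lemma}\label{lem:network}
Let $K$ consist of the closed orbit $x=y=0$ in each cylinder and the orbit through the point $(0,0,0)$ of each tube. Then $K$ is a conservative network for $X$.
\end{lemma}

\begin{proof}
The closed orbits are saddles, with unstable manifolds $y=0$ and stable manifolds $x=0$. On the initial square of a tube, the unstable manifold coming from the initial cylinder is the line $t=0$. By \eqref{eq:tube}, the stable manifold leading to the terminal cylinder is the line $u=0$. These lines meet transversally at the corner.

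In a cylinder, $X$ preserves $dx\wedge dy\wedge du$, and its contraction with this form is $d(xy)\wedge du+\varepsilon\,dx\wedge dy$. This restricts to $dt\wedge du$ on both ends, and \eqref{eq:tube} preserves $dt\wedge du$. Transporting it along the tubes gives a closed, nowhere zero 2-form with kernel spanned by $X$. Such a form is the contraction of $X$ with an invariant volume form.
\end{proof}

\subsection{Unwinding}
Given $n$ layered strands, let $\Delta_i$ denote a full twist of the $i$ lowest strands. The twist is made in a disc lying below the other strands, in the sense that turns the $t$-axis towards the $u$-axis. The braids $\Delta_1,\dots,\Delta_n$ commute. Configurations with a given height order form a convex set, so it does not matter where along a layered stretch these twists are inserted.

\begin{lemma}[Unwinding Lemma]\label{lem:unwind}
Suppose that $n$ orbits enter a cylinder of sign $\varepsilon$ at heights $0<c_1<\dots<c_n\leq\eta$. Suppose that along the $i$th orbit the angle runs from $u_i^{\rm in}$ to $u_i^{\rm out}+2\pi\varepsilon k_i$, where $u_i^{\rm in},u_i^{\rm out}\in[-1,1]$ and $k_i\in\Z$. Put $k_{n+1}=0$ and
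\[
T=\prod_{i=1}^n\Delta_i^{\,k_i-k_{i+1}}.
\]
Then the orbits are isotopic in the cylinder, relative to their ends, to horizontal segments in the block with the braid $T^\varepsilon$ inserted.
\end{lemma}

\begin{proof}
The hyperbolas $xy=c_i$ are disjoint arcs in the $(s,t)$-rectangle. Straighten them to the segments $t=c_i$, fixing their ends, and extend this isotopy by rotation. The $i$th strand now crosses the round annulus $t=c_i$. Within this annulus it is isotopic to the segment from $u_i^{\rm in}$ to $u_i^{\rm out}$ with $\varepsilon k_i$ turns about the axis inserted.

Rotating a round disc that contains just the $i$ innermost strands through one turn gives $\Delta_i$. Indeed, the axis carries no strand, so the disc can be shrunk into the cross-section of the block while staying below the remaining strands. Doing this $\varepsilon(k_i-k_{i+1})$ times for each $i$ turns strand $j$ exactly $\varepsilon k_j$ times.
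\end{proof}

\subsection{Universality}
We now have what we need for the main theorem.

\begin{theorem}\label{thm:main}
The network $K$ is universal. Consequently, every closed, connected, oriented 3-manifold $M$ contains a template whose closed orbits represent every link in $M$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:diagram}, it suffices to consider an arc diagram $L$. Choose integers $k_j$, for $j\in S$, such that
\begin{enumerate}
\item they strictly decrease with height along each branch line;
\item they agree at corresponding points of the branch lines of $v'$ and $v''$; and
\item $\exp(2-2\pi k_j)\leq\eta$ for all $j$.
\end{enumerate}

\emph{Step 1: Finding the orbits.}
We look for heights $c=(c_j)\in[0,\eta]^S$. If $L$ arrives at $j$ along the edge $e$ and leaves along the edge $f$, put
\[
u_j^{\rm in}=b_e+\eta-c_{j^-},\qquad u_j^{\rm out}=a_f+c_{j^+}.
\]
Both numbers lie in $[-1,1]$. Writing $\varepsilon_j$ for the sign of the vertex of $j$, consider the equations
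\begin{equation}\label{eq:fixed}
c_j=\exp\bigl(-2\pi k_j-\varepsilon_j(u_j^{\rm out}-u_j^{\rm in})\bigr),\qquad j\in S.
\end{equation}
The right-hand side is a continuous map of the cube $[0,\eta]^S$ to itself, so Brouwer's theorem gives a solution. It satisfies $|\log c_j+2\pi k_j|\leq2<\pi$. Hence on each branch line the $c_j$ are distinct and in the same order as the points of $L$.

By \eqref{eq:cylinder} and \eqref{eq:fixed}, the orbit entering the cylinder of $j$ at $(u_j^{\rm in},c_j)$ leaves at angle $u_j^{\rm out}+2\pi\varepsilon_jk_j$. It therefore enters the tube of $f$ at $(u,t)=(c_{j^+},c_j)$. By \eqref{eq:tube}, it reaches the next cylinder at $(u_{j^+}^{\rm in},c_{j^+})$. These segments close up to a finite union $L'$ of closed orbits, each traversed once.

\emph{Step 2: Identifying the link.}
In its tube, the strand from $j$ to $j^+$ has height $(1-s)c_j+sc_{j^+}$. By \eqref{eq:order}, the strands in each tube are layered in the order given by $L$. This is where we use that the diagram has no crossings.

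Apply the Unwinding Lemma in every cylinder. The integers $k_j$ are the same at $v'$ and $v''$, and the signs are opposite. The inserted braids are therefore $T$ and $T^{-1}$ for the same $T$. Every strand in the block of $v'$ passes through a single tube to the block of $v''$, and these are all the strands in that block. We can thus slide $T$ along this layered stretch and cancel it against $T^{-1}$. What remains is isotopic to $L$ by Lemma~\ref{lem:layered}.

\emph{Step 3: Approaching the network.}
Add the same large integer to all the $k_j$, so that $\max c_j\to0$. In each tube, $L'$ approaches the connecting orbit. In each cylinder, the part of a strand with $y\geq x$ has $x\leq\sqrt{c_j}$, and its angle differs by $c_{j^-}$ from that of the incoming connecting orbit at the same value of $y$. The part with $x\geq y$ approaches the outgoing connecting orbit in the same way. So $L'$ can be found in any neighbourhood of $K$.

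This proves that $K$ is universal, and (H1) and (H2) provide the template.
\end{proof}

\section{Reeb flows}

Away from its closed orbits, a network consists of finitely many compact arcs. This allows us to impose a local geometric condition near $K$ in \emph{two rounds}, each concerning a compact 1-manifold $C\subset K$.

In the first round, $C$ is the union of the closed orbits. In the second, $C$ consists of one compact segment of each connecting orbit, so long that the condition already holds near the closure of $K-C$. A change supported in a sufficiently thin tubular neighbourhood of $C$, away from its ends, does not disturb the condition near that closure.

Our contact structures are positive and cooriented.

\begin{theorem}\label{thm:reeb}
Every closed, connected contact 3-manifold $(M,\xi)$ has a contact form $\alpha$ whose Reeb flow contains every link in $M$. The same is true of every contact form sufficiently $C^2$-close to $\alpha$.
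\end{theorem}

\begin{proof}
Take $K$, $X$ and $\Omega$ from the previous section, and any contact form $\alpha$ for $\xi$. By moving $(K,X,\Omega)$ by isotopies and multiplying $\alpha$ by positive functions, we will arrange that
\[
d\alpha=\Omega\quad\text{and}\quad\alpha(X)>0
\]
near $K$. We describe both rounds at once.

Any oriented curve can be made positively transverse to $\xi$ by an isotopy supported in a given neighbourhood of it, relative to end segments that are already positively transverse \cite[Section~3.3]{Geiges}. So we may assume that $\alpha(X)>0$ on $C$. Then $\alpha\wedge\Omega>0$ on $C$.

On a thin tubular neighbourhood of $C$, the radial homotopy formula gives a primitive $b$ of the closed form $\Omega-d\alpha$. It vanishes at every point of $C$, and it vanishes identically near the ends of $C$. The forms $\alpha_s=\alpha+sb$ are contact near $C$, because on $C$
\[
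\alpha_s\wedge d\alpha_s=(1-s)\,\alpha\wedge d\alpha+s\,\alpha\wedge\Omega>0.
\]

We now apply Gray's argument. Let $Y_s\in\ker\alpha_s$ be the field for which $b+\iota_{Y_s}d\alpha_s$ vanishes on $\ker\alpha_s$. It is zero on $C$ and near the ends. Cut it off away from $C$ and let $\psi$ be its time-one map. Then $\psi^*\alpha_1=f\alpha$ near $C$, for a positive function $f$ equal to $1$ near the ends. Extend $f$ to a positive function on $M$ equal to $1$ outside the tubular neighbourhood. Replacing $(X,\Omega)$ by its pullback under $\psi$, and $\alpha$ by $f\alpha$, completes the round.

After both rounds, the Reeb field is a positive multiple of $X$ near $K$, so it has a universal network. The last assertion follows from the Stability Lemma.
\end{proof}

Every closed oriented 3-manifold admits a contact structure \cite[Chapter~4]{Geiges}. Hence every such manifold has a nonsingular volume-preserving flow containing all of its links.

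\begin{question}
Theorem~\ref{thm:reeb} concerns smooth isotopy classes. Can one Reeb flow contain every transverse link up to transverse isotopy?
\end{question}

\section{Steady Euler flows}

We end by prescribing the metric. A \emph{Beltrami field} is a solution of $\curl X=\lambda X$ for a constant $\lambda\neq0$. It is a steady Euler flow, with pressure $-|X|^2/2$.

In this section $\vol$ is the Riemannian volume form, and a closed 2-form $\Omega$ determines its field $X$ by $\iota_X\vol=\Omega$. Moving $\Omega$ by an isotopy moves the orbits of $X$ by the same isotopy. The field is Beltrami exactly when the closed 2-form
\[
E(\Omega)=d{*}\Omega-\lambda\Omega
\]
vanishes. We make it vanish near a universal network in the same two rounds as before.

\subsection{Solving the equation near a network}

\begin{lemma}[Formal Solution Lemma]\label{lem:formal}
Let $C$ be a disjoint union of finitely many closed orbits and compact orbit segments of the field of $\Omega$. Suppose that $E(\Omega)=0$ near the ends of $C$. After moving $\Omega$ by an isotopy that fixes $C$ pointwise, there are 1-forms $a$ of arbitrarily small $C^2$-norm such that $da=0$ on $C$ and $E(\Omega+da)$ vanishes to infinite order on $C$. The isotopy and $a$ are supported in any given neighbourhood of $C$, away from its ends.
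\end{lemma}

\begin{proof}
Use positively oriented Fermi coordinates $(z,\tau)=(z_1,z_2,\tau)$ along a component of $C$, where $\tau$ is arclength in the direction of $X$. Writing $J$ for the positive quarter turn of the $z$-plane, we have
\begin{align*}
g&=|dz|^2+2\varpi\,(Jz\cdot dz)\,d\tau+(1-2\kappa\cdot z)\,d\tau^2+O(|z|^2),\\
X&=f\,(\partial_\tau+Az\cdot\partial_z)+O(|z|^2).
\end{align*}
Here $\kappa(\tau)$ is the curvature vector, $\varpi(\tau)$ is the rate of rotation of the normal frame, $A(\tau)$ is a $2\times2$ matrix, and $f(z,\tau)>0$. It follows that
\[
{*}\Omega=f\bigl((1-2\kappa\cdot z)\,d\tau+(Az+\varpi Jz)\cdot dz\bigr)+O(|z|^2).
\]
So $E(\Omega)$ vanishes on $C$ if and only if, at $z=0$,
\begin{equation}\label{eq:jet}
A-(\tfrac12\lambda-\varpi)J\ \text{ is symmetric},\qquad\text{and}\qquad d_z\log f=2\kappa\cdot dz.
\end{equation}

\emph{Step 1: The first condition.}
Suppose that the component is a segment. Let $P$ and $R$ be fundamental solutions of $P'=AP$ and $R'=(\frac12\lambda-\varpi)JR$, with $R(\tau)$ a rotation and $\det P>0$. Put $G=R^{-1}P$. The first condition in \eqref{eq:jet} says that $G'G^{-1}$ is symmetric, and this holds near the ends.

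Symmetric matrices and their brackets span $\mathfrak{gl}_2(\R)$. By the Chow--Rashevskii theorem, any two points of the universal cover of $GL_2^+(\R)$ are joined by a piecewise smooth path $\widetilde G$ with $\widetilde G'\widetilde G^{-1}$ symmetric. This condition is invariant under reparametrisation, so corners can be smoothed by pausing at them. We may therefore choose a smooth such $\widetilde G$ that equals $G$ near the ends and is homotopic to $G$ relative to them.

The loop $B=R\widetilde GP^{-1}$ is null-homotopic and is the identity near the ends. Hence the germ $(z,\tau)\mapsto(B(\tau)z,\tau)$ is the end of an isotopy of the required kind. Pushing $\Omega$ forward replaces $P$ by $R\widetilde G$ and establishes the first condition.

On a closed component, first arrange the condition on a short arc by making $\widetilde G$ constant there, which needs only a $B$ close to the identity. Then treat the complementary segment as above.

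\emph{Step 2: The second condition.}
Let $m_\tau(z)$ be linear in $z$. The map $(z,\tau)\mapsto((1+\frac13m_\tau(z))z,\tau)$ has Jacobian $1+m_\tau(z)+O(|z|^2)$. Pulling $\Omega$ back by it leaves $A$ unchanged and multiplies $f$ by $1+m_\tau(z)$ to first order. Choose $m_\tau$ to give the second condition in \eqref{eq:jet}; it vanishes near the ends. When cut off in a thin neighbourhood of $C$, the map is $C^1$-close to the identity and hence isotopic to it.

\emph{Step 3: Higher orders.}
Suppose that the error is $O(|z|^k)$ for some $k\geq1$. Write its part of degree $k$ in $z$ as $e\,dz_1\wedge dz_2+\mu\wedge d\tau$, where $\mu=\mu_1dz_1+\mu_2dz_2$. The error is closed, and taking terms of degree $k-1$ in its derivative gives $d_z\mu=0$. Thus $\mu=d_z\nu$ for a polynomial $\nu$ of degree $k+1$.

Choose a form $a'=a'_1dz_1+a'_2dz_2$ and a function $\phi$, homogeneous polynomials of degree $k+2$ in $z$, with
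\[
d_za'=-\nu\,dz_1\wedge dz_2,\qquad(\partial_1^2+\partial_2^2)\phi=e.
\]
We use fixed linear right inverses, so that $a_k=a'+\phi\,d\tau$ is smooth in $\tau$ and vanishes near the ends. Then
\[
{*}da_k=-\nu\,d\tau+\partial_2\phi\,dz_1-\partial_1\phi\,dz_2+O(|z|^{k+2}),
\]
and so
\[
E(da_k)=-\mu\wedge d\tau-e\,dz_1\wedge dz_2+O(|z|^{k+1}).
\]
Adding $da_k$ therefore reduces the error to $O(|z|^{k+1})$.

By Borel's lemma there is a smooth form $a$, vanishing near the ends, with Taylor series $\sum_{k\geq1}a_k$ along $C$. It is $O(|z|^3)$. Let $\chi_\rho$ be a cut-off at scale $\rho$, equal to $1$ for $|z|\leq\rho$ and to $0$ for $|z|\geq2\rho$. Then $\chi_\rho a$ has the same Taylor series and has $C^2$-norm $O(\rho)$.
\end{proof}

\begin{proposition}\label{prop:local}
Let $U\subset M$ be an open set containing a conservative universal network. For every Riemannian metric on $U$ and every $\lambda\neq0$, there is a vector field with a universal network in $U$ near which $\curl X=\lambda X$.
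\end{proposition}

\begin{proof}
In each round, first apply Lemma~\ref{lem:formal}, taking $a$ small enough for the Stability Lemma. We obtain a universal network $K\supset C$ for which $E=E(\Omega)$ vanishes to infinite order on $C$. In the second round $K$ is unchanged, by Remark~\ref{rmk:distance}, and $E=0$ near the closure of $K-C$.

The radial homotopy formula gives a primitive $b$ of $E$ near $C$. It vanishes to infinite order on $C$ and is zero near the ends. Extend $\chi_\rho b$ by zero. Every $C^m$-norm of this form is $O(\rho^N)$ for every $N$.

Let $\Delta=dd^*+d^*d$ be the Hodge Laplacian on 1-forms. Since $K$ has measure zero, it has smoothly bounded neighbourhoods of arbitrarily small volume. By the Weitzenb\"ock formula and the Sobolev inequality, we can fix one on which the least Dirichlet eigenvalue of $\Delta$ exceeds $\lambda^2$. There, solve the Dirichlet problem $(\Delta-\lambda^2)\beta=\chi_\rho b$ and put
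\[
\omega=(d{*}+\lambda)\,d\beta.
\]
This 2-form is closed, and its $C^2$-norm is $O(\rho^2)$ by elliptic estimates. Moreover,
\[
E(\omega)=(d{*}d{*}-\lambda^2)\,d\beta=d(\Delta-\lambda^2)\beta=d(\chi_\rho b).
\]

Hence $E(\Omega-\omega)=0$ within distance $\rho$ of $C$. In the second round it also vanishes on a neighbourhood of the closure of $K-C$ that is independent of $\rho$. For small $\rho$, the field of $\Omega-\omega$ has a universal network by the Stability Lemma. By Remark~\ref{rmk:distance}, the part corresponding to $C$ has moved by only $O(\rho^2)$, and the rest moves by an amount tending to zero. So the equation holds near the new closed orbits after the first round, and near the whole new network after the second.
\end{proof}

\subsection{Global solutions}
To pass from local to global solutions we follow Enciso and Peralta-Salas \cite{EP}.

\begin{theorem}\label{thm:punctured}
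Let $M^\circ$ be $M$ with a point removed. For every Riemannian metric on $M^\circ$ and every $\lambda\neq0$, there is a solution of $\curl Y=\lambda Y$ on $M^\circ$ with a universal network. In particular, the closed orbits in one compact hyperbolic set represent every link in $M$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:main} and Proposition~\ref{prop:local}, there is a Beltrami field $X$ defined near a universal network $K\subset M^\circ$. Choose a smoothly bounded compact neighbourhood of $K$ in the domain of $X$. Its complement has finitely many components, and these can be joined by arcs that miss $K$, by general position. Drilling out the arcs leaves a compact neighbourhood $N$ of $K$ with $M^\circ-N$ connected.

We apply the Lax--Malgrange theorem \cite{Lax,Malgrange}. It concerns an elliptic operator on a connected noncompact manifold whose adjoint has unique continuation, and a compact set $N$ whose complement has no relatively compact component. It states that solutions near $N$ can be approximated in any $C^m$-norm on $N$ by global solutions. The operator $\Delta-\lambda^2$ is formally self-adjoint and has unique continuation \cite{Aronszajn}.

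Identify vector fields with 1-forms. Since $\Delta X=\lambda^2X$, there is a field $Z$ on $M^\circ$ with $\Delta Z=\lambda^2Z$ that is as $C^3$-close to $X$ on $N$ as we wish. Put
\[
Y=\frac1{2\lambda^2}(\curl+\lambda)\curl Z.
\]
Then $2\lambda^2(\curl-\lambda)Y=\curl(\Delta-\lambda^2)Z=0$. The operator taking $Z$ to $Y$ fixes $X$, so $Y$ is $C^1$-close to $X$ on $N$. The Stability Lemma completes the proof.
\end{proof}

For the round sphere we need the inverse localisation theorem of Enciso, Peralta-Salas and Torres de Lizaur \cite[Section~2]{EPT}, which reads as follows. Let $W$ be the unit sphere $S^3$ or the flat torus $(\R/2\pi\Z)^3$, and fix normal coordinates at a point of $W$. Let $Y$ satisfy $\curl Y=Y$ on $\R^3$, and let $m$ and $\delta>0$ be given. Then for every sufficiently large odd integer $\lambda$ there is a field $V$ on $W$ with $\curl V=\lambda V$ whose components in these coordinates satisfy
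\[
\|V(\,\cdot\,/\lambda)-Y\|_{C^m(B)}<\delta,
\]
where $B\subset\R^3$ is the unit ball.

\begin{theorem}\label{thm:sphere}
There is a real-analytic steady Euler flow on the round 3-sphere that contains every link. It can be chosen to be a Beltrami field with any sufficiently large odd eigenvalue. The same holds on the flat 3-torus for all links that lie in a ball.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:punctured} with $M^\circ=\R^3$, the Euclidean metric and $\lambda=1$. We may start with the network inside $B$, and the proofs above keep it there. This gives a field $Y$ with $\curl Y=Y$ on $\R^3$ and a universal network in $B$.

Apply inverse localisation with $m=1$, and with $\delta$ small enough for the Stability Lemma. The closed orbits of $V(\,\cdot\,/\lambda)$ in $B$ represent every link in a ball. The same is therefore true of the closed orbits of $V$ in a ball of radius $1/\lambda$ in $W$. Finally, $V$ is real-analytic by elliptic regularity, and every link in $S^3$ lies in a ball.
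\end{proof}

\begin{question}
Can the puncture in Theorem~\ref{thm:punctured} always be filled? That is, does every closed oriented Riemannian 3-manifold have a steady Euler flow containing all of its links? We do not know this even for the flat torus.
\end{question}

\end{document}
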